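\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fD}{\mathfrak D}
\newcommand{\ii}{\mathrm i}
\newcommand{\As}[1]{\textup{(\textbf{#1})}}

\begin{document}
\title{A Gibbs characterization of the Airy$_\beta$ line ensemble for $\beta>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
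The Airy$_\beta$ line ensemble is the soft-edge scaling limit of Dyson's Brownian motion. For each $\beta>2$, we show that, after a parabolic shift, it is a Gibbs measure for Brownian paths with an inverse-square pair potential. We prove that, up to an independent vertical shift, it is the only such measure that becomes stationary when the parabola is added back. We assume no moment bound, no asymptotic density of the curves, and no stochastic differential equation. For $\beta=2$, this uniqueness was predicted by Okounkov and Sheffield and proved by Aggarwal and Huang. Our proof derives the Dyson dynamics from the Gibbs property through a Li--Yau inequality in infinite dimensions and a balance of pressure.

\tableofcontents

\section{Introduction}\label{s:1}
Dyson's Brownian motion describes the eigenvalues of a Gaussian random matrix whose entries evolve in time. In coordinates adapted to the largest eigenvalues, it is the stochastic differential equation (SDE)
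\begin{equation}\label{:11}
dX_i^N=dB_i+\frac\beta2\sum_{j\ne i}^N\frac{dt}{X_i^N-X_j^N}-\frac\beta2\Big(N^{1/3}+\frac{X_i^N}{2N^{1/3}}\Big)dt .
\end{equation}
The values $\beta=1,2,4$ come from real, complex, and quaternion matrices, but every $\beta>0$ is allowed. As $N\to\infty$, the stationary solution converges to a family of curves $\cA=(\cA_i)_{i\in\mathbb N}$, the Airy$_\beta$ line ensemble \cite{La,GXZ,HZ}. At a fixed time, $\cA$ is the Airy$_\beta$ random point field.

For $\beta=1,2,4$, Osada and Tanemura \cite{OT} identified the limit as a solution of the infinite-dimensional SDE (ISDE)
\begin{equation}\label{:12}
dX_i=dB_i+\frac\beta2\lim_{r\to\infty}\Big(\sum_{j\ne i,\ |X_j|<r}\frac1{X_i-X_j}-\frac{2\sqrt r}{\pi}\Big)dt .
\end{equation}
See \cite{La,SO} for other values of $\beta$. The density of particles near $-\infty$ is built into \eqref{:12}, and the uniqueness theorems of \cite{OT} concern solutions whose one-time laws are absolutely continuous with respect to equilibrium. Huang and Zhang \cite{HZ} characterized $\cA$ for all $\beta$ by an SDE for its Stieltjes transform, together with a quantitative condition of closeness to the Airy function. In each case, both the dynamics and the behavior at infinity are prescribed.

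For $\beta=2$, a local rule suffices. Corwin and Hammond \cite{CH} showed that $\cA$ minus a parabola has the Brownian Gibbs property: finitely many curves, given the rest, are non-intersecting Brownian bridges. Following Okounkov and Sheffield, they conjectured that this property and stationarity determine $\cA$ up to a vertical shift. Aggarwal and Huang \cite{AH} proved this, and in fact needed an assumption on the top curve only. Gorin, Xu, and Zhang \cite[Section 1]{GXZ} point out that no extension of this approach to general $\beta$ was known.

The purpose of this paper is to prove the corresponding characterization for every $\beta>2$.

We first explain which Gibbs property to expect. The drift of \eqref{:11} is $\nabla\log\psi$, where
\[
\psi(x)=\prod_{i<j}(x_i-x_j)^{\beta/2}\exp\Big(-\frac\beta2\sum_i\Big(N^{1/3}x_i+\frac{x_i^2}{4N^{1/3}}\Big)\Big).
\]
The classical computation for the Calogero--Sutherland model \cite{Su} gives
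\begin{equation}\label{:13}
\frac{\Delta\psi}{2\psi}=\frac{\beta(\beta-2)}4\sum_{i<j}\frac1{(x_i-x_j)^2}+\frac{\beta^2}8\sum_i\Big(x_i+\frac{x_i^2}{4N^{2/3}}\Big)+\mathrm{const}.
\end{equation}
Bridges of \eqref{:11} are therefore Brownian bridges weighted by the potential \eqref{:13}. The divergent term $N^{1/3}$ has disappeared. The quadratic term vanishes in the limit, and a parabolic shift removes the linear term. Only the inverse-square interaction remains, and it needs no renormalization.

In Theorem \ref{l:21}, we verify that the limit has this Gibbs property. In Theorem \ref{l:22}, our main result, we prove that the Gibbs property and stationarity characterize $\cA$. In Theorem \ref{l:23}, we deduce the extremal stationary Gibbs measures and the mixing property of $\cA$.

The difficulty is that the Gibbs property amounts to an equation of second order in time, whereas \eqref{:12} is of first order. It prescribes the acceleration of each curve but not its drift. We write the drift of the $i$th curve as the Dyson drift plus an unknown excess, and we denote by $u_i$ the mean of the forward and backward excesses. The crucial step is the inequality
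\begin{equation}\label{:14}
u_1\ge u_2\ge u_3\ge\cdots,
\end{equation}
which we prove in Proposition \ref{l:key}. The other main ingredient is the identity
\begin{equation}\label{:15}
\E[P_m]=\beta^2m/8
\end{equation}
for the total force $P_m$ exerted on the first $m$ curves by the others. Comparing \eqref{:15} for $m=1$ and for $m\to\infty$, we show that equality holds in \eqref{:14}. The gaps then solve the Dyson ISDE. A loop equation yields rigidity, and a coupling yields uniqueness.

We use several known ideas. The forward and backward drifts are those of Nelson \cite{Ne}. Inequality \eqref{:14} is modeled on Li and Yau \cite{LY}, and its proof on Bismut's formula \cite{Bi}. Monotonicity of gaps under the Dyson dynamics was exploited by Tsai \cite{Ts}, and log-concavity of the path measure for $\beta\ge2$ by Wu \cite{Wu}. The moment method for the loop equation follows Bourgade, Mody, and Pain \cite{BMP}, and the final coupling is in the spirit of \cite{La,HZ}. Fixed-time laws of log-gases have recently been characterized by loop equations and DLR equations \cite{BH,Ass,CL}. Those works take the logarithmic interaction as given, while here it has to be derived. We do not use \cite{AH} or the characterization theorem of \cite{HZ}.

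Section \ref{s:2} states the main theorems. Section \ref{s:3} derives the Dyson dynamics and rigidity from the Gibbs property, and Section \ref{s:4} proves the main theorems. Section \ref{s:5} (Appendix 1) estimates the linearized Dyson flow. Section \ref{s:6} (Appendix 2) deduces rigidity from the loop equation.

\section{Main results}\label{s:2}
Throughout the paper, $\beta>2$ and
\[
\theta=\beta/2,\qquad\gamma=\theta(\theta-1)>0,\qquad g=\theta^2/2,\qquad\fa_j=-(3\pi j/2)^{2/3}.
\]
A \emph{line ensemble} is a sequence $L=(L_i)_{i\in\mathbb N}$ of random continuous functions on $\R$ such that, almost surely, $L_1>L_2>\cdots$ and
\[
\int_{-T}^T\sum_{j>k}(L_k-L_j)^{-2}dt<\infty\quad\text{for all }k,T\in\mathbb N .
\]
The last condition makes the weight \eqref{:21} below meaningful. Let $\cG(k,t_1,t_2)$ be the $\sigma$-field generated by the $L_j(t)$ with $j>k$ or $t\notin(t_1,t_2)$. We consider the following conditions.

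\smallskip\noindent
\As{GP} For all $k$ and $t_1<t_2$, the law of $(L_1,\dots,L_k)$ on $[t_1,t_2]$ given $\cG(k,t_1,t_2)$ is that of independent standard Brownian bridges $x_1,\dots,x_k$ with the given endpoints, reweighted by a constant multiple of
\begin{equation}\label{:21}
\mathbf 1(x_1>\dots>x_{k+1})\exp\Big(-\gamma\int_{t_1}^{t_2}\sum_{i\le k}\sum_{j>i}\frac{dt}{(x_i-x_j)^2}\Big).
\end{equation}
Here $x_j=L_j$ for $j>k$.

\smallskip\noindent
\As{ST} The process $X=(X_i)_{i\in\mathbb N}$ given by $X_i(t)=L_i(t)+gt^2/2$ is stationary.

\smallskip
For $\gamma=0$, \As{GP} is the Brownian Gibbs property.

We use two known facts about $\cA$. First, for each $k$, the top $k$ curves of the stationary solution of \eqref{:11} converge in law to $(\cA_1,\dots,\cA_k)$, uniformly on compact time intervals \cite{La,GXZ,HZ}. Our time scale is that of \cite{OT}, and time $t$ here is time $\theta t$ in \cite{HZ}. Second, $\cA_j(0)-\fa_j\to0$ in probability as $j\to\infty$ \cite[Section 1.3]{HZ}. The second fact serves only to fix an additive constant.

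\begin{theorem}\label{l:21}
Assume $\beta>2$. Then $(\cA_i(t)-gt^2/2)_{i\in\mathbb N,\,t\in\R}$ is a line ensemble satisfying \As{GP} and \As{ST}.
\end{theorem}

\begin{theorem}\label{l:22}
Assume $\beta>2$. Let $L$ be a line ensemble satisfying \As{GP} and \As{ST}. Then the following hold.\\
\textup{(1)} There is a random variable $Z$ such that $\lim_j(X_j(t)-\fa_j)=Z$ a.s.\ for each $t$.\\
\textup{(2)} $X-Z$ has the law of the Airy$_\beta$ line ensemble and is independent of $Z$.
\end{theorem}

\begin{theorem}\label{l:23}
Assume $\beta>2$.\\
\textup{(1)} The extreme points of the convex set of laws satisfying \As{GP} and \As{ST} are exactly the laws of $(\cA_i(t)-gt^2/2+c)_{i,t}$, $c\in\R$.\\
\textup{(2)} $\cA$ is mixing under time shifts.
\end{theorem}

\begin{remark}
(1) The value of $g$ in \As{ST} is only a normalization. If $L$ satisfies \As{GP} and $L+\kappa t^2/2$ is stationary for some $\kappa\in\R$, then the proof of Lemma \ref{l:32} gives $\kappa>0$. Brownian scaling preserves \As{GP} and reduces $\kappa$ to $g$.

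\noindent(2) For $\beta=4$, $\cA$ is the equilibrium solution of \eqref{:12} by \cite[Theorem 2.7]{OT}. Theorem \ref{l:22} thus characterizes that solution without reference to the Airy random point field. Theorem \ref{l:21} is a two-sided counterpart of the Girsanov formula \cite[Theorem 2.5]{OT}. For $\beta=2$, ergodicity of $\cA$ is due to Corwin and Sun \cite{CS}.

\noindent(3) We leave two questions open. For $\beta<2$, the potential in \eqref{:21} is attractive and our proof does not apply. Also, we assume that the whole ensemble is stationary, whereas the theorem of \cite{AH} for $\beta=2$ only requires the top curve to be close to a parabola.
\end{remark}

\section{From the Gibbs property to the Dyson dynamics}\label{s:3}
In this section, $L$ satisfies \As{GP} and \As{ST}. For $x_1>x_2>\cdots$, we set
\[
x_{ij}=x_i-x_j,\qquad y_a=x_{a,a+1},\qquad s_j=x_{1j},\qquad c_{ij}=\theta x_{ij}^{-2},
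\]
\[
P_m=2\gamma\sum_{i\le m<j}x_{ij}^{-3},\qquad V^n=\gamma\sum_{i<j\le n}x_{ij}^{-2},\qquad G_i^n=\sum_{j\le n,\,j\ne i}\frac\theta{x_{ij}} .
\]
We call $P_m$ the \emph{pressure}. These quantities take the same values at $L(t)$ and $X(t)$. When no time is indicated, we evaluate them at $X(0)$. Let $\cC^n$ be the symmetric matrix given by $(\cC^nh)_i=\sum_{j\le n,\,j\ne i}c_{ij}(h_i-h_j)$. On $\R^n$,
\begin{equation}\label{:31}
G^n=\cC^nx,\qquad\nabla G^n=-\cC^n,\qquad\tfrac12\Delta G_i^n+G^n\cdot\nabla G_i^n=\partial_iV^n .
\end{equation}
The last identity is the derivative of $V^n=\frac12\sum_j((G_j^n)^2+\partial_jG_j^n)$. By Jensen's inequality,
\begin{equation}\label{:32}
x_{ij}^{-p}\le(j-i)^{-p-1}\sum_{i\le a<j}y_a^{-p}\qquad(i<j,\ p>0).
\end{equation}
We write $\|\cdot\|_p$ for the norm of $L^p(\PP)$. Constants $C$ may change from line to line.

\subsection{Integration by parts and the pressure}\label{s:31}
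Let $m\le k$ and $\cG=\cG(k,t_1,t_2)$. Let $\varphi\ge0$ be continuous, piecewise linear, and zero outside $(t_1,t_2)$. With $S_m=L_1+\dots+L_m$, we set
\[
\cN_m(\varphi)=\int\dot\varphi\,dS_m-\int\varphi P_m\,dt .
\]
The first term is a finite linear combination of values of $S_m$. For a functional $F$, let $F'$ be its derivative at $\varepsilon=0$ when $\varepsilon\varphi$ is added to each of $L_1,\dots,L_m$.

\begin{lemma}\label{l:31}
\textup{(1)} Both terms of $\cN_m(\varphi)$ are integrable given $\cG$. If $F$ is bounded and locally absolutely continuous in $\varepsilon$, and $F'$ is integrable given $\cG$, then
\[
\E[F'\mid\cG]=\E[F\cN_m(\varphi)\mid\cG].
\]
\textup{(2)} For $J=\sum_{i\le k}\lambda_i\int\dot\varphi\,dL_i$ with $\lambda_i\in\R$, and for $p\ge1$,
\[
\E\big[\,|J-\E[J\mid\cG]|^p\bigm|\cG\big]\le C_p\Big(\sum_i\lambda_i^2\int\dot\varphi^2dt\Big)^{p/2}.
\]
\end{lemma}
\begin{proof}
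We condition on $\cG$ and on the component of the bridges orthogonal to the above shift. What remains is a density $\rho(\varepsilon)$ on a line, equal to a Gaussian density times \eqref{:21}. It is positive and $C^1$ on a half-line $(\varepsilon_0,\infty)$, where $\rho'=-\cN_m(\varphi)\rho$, and it vanishes elsewhere.

At $\varepsilon_0$, the curves $m$ and $m+1$ touch at some $t_0\in(t_1,t_2)$. By \As{GP}, all curves obey L\'evy's modulus of continuity. Hence $y_m(t)^2\le C|t-t_0|\log(1/|t-t_0|)$ near $t_0$, and $\int y_m^{-2}dt=\infty$. Therefore $\rho(\varepsilon_0+)=0$.

Given $\cG$, the variable $\int\dot\varphi\,dS_m$ has Gaussian tails because \eqref{:21} is bounded. Since $P_m\ge0$, integrating $\rho'$ shows that $\int\varphi P_mdt$ is integrable. Integrating $(F\rho)'$ gives (1).

The weight \eqref{:21} is log-concave because $\gamma>0$. Reweighting a Gaussian measure by a log-concave function does not increase the centered absolute moments of order $p\ge1$ of a linear functional \cite[Theorem 5.1]{BL}. This gives (2).
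\end{proof}

Let $\mathcal I$ be the $\sigma$-field of events of $X$ invariant under time shifts.

\begin{lemma}\label{l:32}
We have $\E[P_m\mid\mathcal I]=gm$ for all $m$. Consequently,
\begin{equation}\label{:33}
\|1/x_{ij}\|_3\le Cj^{1/3}/(j-i)\qquad(i<j).
\end{equation}
\end{lemma}
\begin{proof}
Let $\varphi=(T-|t|)_+$, $\cG_T=\cG(m,-T,T)$, and $A_T=T^{-2}\int\varphi P_mdt$. By \As{ST},
\[
T^{-2}\int\dot\varphi\,dS_m=T^{-2}\big(2S_m(0)-S_m(T)-S_m(-T)\big)\to gm
\]
in probability as $T\to\infty$. By Lemma \ref{l:31}, the left-hand side has conditional mean $\E[A_T\mid\cG_T]$ and conditional variance $O(T^{-3})$. Hence $\E[A_T\mid\cG_T]\to gm$ in probability.

The ergodic theorem gives $A_T\to\E[P_m\mid\mathcal I]\in[0,\infty]$ a.s. We multiply $A_T$ by the indicator of $\{\E[A_T\mid\cG_T]\le gm+1\}$ and apply Fatou's lemma, which yields $\E P_m\le gm+1$. Both convergences thus hold in $L^1$. Up to null sets, $\mathcal I\subset\cG_T$, so the first claim follows. It implies $\E y_a^{-3}\le Ca$, and \eqref{:32} gives \eqref{:33}.
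\end{proof}

Take $\varphi=(1-|t|)_+$. By Lemmas \ref{l:31} and \ref{l:32}, $\E|\cN_m(\varphi)|\le Cm$. We define integrable functions $o_i$ of $X(0)$ by
\[
2(o_1+\dots+o_m)=-\E[\cN_m(\varphi)\mid X(0)].
\]
Then
\begin{equation}\label{:34}
\E[\partial_iF]=-2\E[Fo_i]
\end{equation}
for bounded functions $F$ of $X(0)$ that are locally Lipschitz in $x_1,\dots,x_i$ with integrable derivatives. Thus $2o_i$ is the logarithmic derivative of the law of $X(0)$.

Although $G_i^n$ may diverge as $n\to\infty$, the limit $H_a=\lim_n(G_a^n-G_{a+1}^n)$ exists, and
\begin{equation}\label{:35}
|H_a|\le\frac{2\theta}{y_a}+\frac{\theta(a-1)}{y_{a-1}}+\theta y_a\sum_{j>a+1}x_{a+1,j}^{-2}.
\end{equation}
We set $D_a=o_a-o_{a+1}-H_a$ and $u_j=-\sum_{a<j}D_a$, so that $D_a=u_a-u_{a+1}$.

\subsection{Key estimate}\label{s:32}
Fix $a\in\mathbb N$, $T\ge2$, and $k>4a$. Let $\cG=\cG(k,-T-1,T+1)$ and $\cF_t=\cG(k,t,T+1)$. Martingales in this subsection refer to the filtration $\{\cF_t\}$ and the law conditioned on $\cG$. We write $x=(L_1,\dots,L_k)$, drop the superscript $k$, and set
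\[
U(t,x)=\gamma\sum_{i\le k<j}(x_i-L_j(t))^{-2}.
\]
We apply Lemma \ref{l:31} with $F=1$ and functions $\varphi$ having a single peak. For $|t|\le T$ and $m\le k$, it shows that
\[
t'\mapsto\E\Big[S_m(t')+\int_t^{t'}(t'-r)P_m(r)\,dr\Bigm|\cF_t\Big]
\]
is affine on $[t,T+1]$. We denote its slope by $b_1(t)+\dots+b_m(t)$. Comparing the slopes at two times, we see that $\sum_{i\le m}b_i+\int P_mdt$ is a martingale. It follows that $S_m-\int\sum_{i\le m}b_i\,dt$ is also a martingale. By \As{GP}, $x$ has the quadratic variation of Brownian motion. Hence
\begin{equation}\label{:36}
dx=b\,dt+dB,\qquad db=\nabla(V+U)\,dt+dM,
\end{equation}
where $B$ is a standard Brownian motion and $M$ is a martingale.

Conditions \As{GP} and \As{ST} are invariant under time reversal, which gives a backward drift $b^-$ in the same way. Lemma \ref{l:31} with the unit tent function centered at $t$ yields, for bounded Lipschitz cylinder functions $F$,
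\begin{equation}\label{:37}
\E[\partial_iF(X(t))\mid\cG]=-\E[F(X(t))(b_i(t)+b_i^-(t))\mid\cG].
\end{equation}
We set $v=b-G$ and $D^+=v_a-v_{a+1}$, and we define $D^-$ likewise from $b^--G$.

Let $\varphi_T$ be $1$ on $[-T,T]$, zero outside $(-T-1,T+1)$, and linear in between. We set
\[
I=\sum_{m\le k}\int\varphi_TP_m\,dt,\qquad\Omega_k=\{\E[I\mid\cG]\le k^{33/16}\}.
\]
By Lemma \ref{l:32}, $\E I\le C_Tk^2$. Thus $\PP(\Omega_k)\to1$ as $k\to\infty$.

\begin{proposition}[Key estimate]\label{l:key}
Let $0\le F\le1$ be a Lipschitz cylinder function vanishing on $\{y_a>R\}$. Then
\begin{equation}\label{:38}
\limsup_{k\to\infty}\sup_{t\in[0,1]}\E\big[\mathbf 1_{\Omega_k}F(X(t))|D^+(t)|\big]\le2\E[FD_a]+\frac{4R}{T-1}.
\end{equation}
In particular, $D_a\ge0$ a.s.\ for every $a$.
\end{proposition}
\begin{proof}
{\bf Step I:} From \eqref{:31}, \eqref{:36}, and It\^o's formula,
\[
dx=(\cC x+v)\,dt+dB,\qquad dv=(\cC v+\nabla U)\,dt+d(\text{local martingale}).
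\]
Fix $t\in[0,1]$. Let $\xi$ solve $\dot\xi=-\cC\xi$ on $[t,T]$ with $\xi(t)=e_a-e_{a+1}$. By Lemma \ref{l:51}, $|\xi_j|\le1$. The process
\[
r\mapsto\xi(r)\cdot\big(x(r)+(T-r)v(r)\big)-\int_t^r(T-r')\,\xi\cdot\nabla U\,dr'
\]
is a martingale when stopped at the first time $\tau_\varepsilon$ at which $\min_{m<k}y_m\le\varepsilon$.

To remove the stopping, we apply Lemma \ref{l:31} to $(1-\varepsilon^{-1}\min_{[0,T]}y_m)_+$. This gives
\[
\PP\Big(\min_{[0,T]}y_m<\varepsilon\Bigm|\cG\Big)\le\varepsilon\,\E\Big[|\cN_m(\varphi_T)|\,;\min_{[0,T]}y_m<\varepsilon\Bigm|\cG\Big]=o(\varepsilon).
\]
On $\{\tau_\varepsilon<T\}$, we have $|G(\tau_\varepsilon)|\le C_k/\varepsilon+|G(t)|$. Moreover, $x$ and $b$ are of class (D) on $[t,T]$. Letting $\varepsilon\to0$, we obtain
\[
y_a(t)+(T-t)D^+(t)=\E\Big[\xi(T)\cdot x(T)-\int_t^T(T-r)\,\xi\cdot\nabla U\,dr\Bigm|\cF_t\Big].
\]
By Lemma \ref{l:51} (1), $\xi(T)\cdot x(T)\ge0$. Hence
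\begin{equation}\label{:39}
D^+(t)\ge-\frac{y_a(t)}{T-1}-\E[\mathcal E\mid\cF_t],\qquad\mathcal E=\int_t^T\sum_{i\le k}|\xi_i||\partial_iU|\,dr .
\end{equation}

\noindent{\bf Step II:} We prove that $\E[\mathbf 1_{\Omega_k}\mathcal E]\to0$ uniformly in $t$. Let $\mathcal W=\int\varphi_T\sum_{m<k}y_m^{-2}dr$. Note that $|\partial_iU|$ increases with $i$ and that $\sum_i|\partial_iU|=P_k$. By Lemma \ref{l:51},
\[
\mathcal E\le2\int_0^T|\partial_{\lceil k/2\rceil}U|\,dr+Ck^{-5/4}\int_0^TP_k\,dr+\mathbf 1(\mathcal W>k^{7/4})\,I .
\]
By Lemma \ref{l:32}, the first two terms have expectations $O(k^{-1})$ and $O(k^{-1/4})$.

For the third term, let
\[
\Psi=\min\{1,e^{\gamma(\mathcal W-k^{7/4})/2}\},\qquad J=\sum_{m\le k}\int\dot\varphi_T\,dS_m .
\]
We apply Lemma \ref{l:31} (1) to $\Psi$ and sum over $m\le k$. The combined shift widens each of the first $k$ gaps by $\varepsilon\varphi_T$. Because $P_m\ge2\gamma y_m^{-3}$, the derivative of $\mathcal W$ is at most $I/\gamma$ in absolute value, and that of $\Psi$ is at most $\Psi I/2$. Hence $\E[\Psi I\mid\cG]\le2\E[\Psi J\mid\cG]$, that is,
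\[
\E[\Psi I\mid\cG]\le\E[\Psi(4J-I)\mid\cG].
\]
H\"older's inequality gives $I\ge c\,\mathcal W^{3/2}k^{-1/2}$ with $c>0$ depending on $T$. Distinguishing whether $\mathcal W\ge k^{7/4}/2$, we find $c'>0$ such that
\[
\E[\Psi I\mid\cG]\le4e^{-\gamma k^{7/4}/4}\E[|J|\mid\cG]+\E[(4J-c'k^{17/8})_+\mid\cG].
\]
On $\Omega_k$, we have $0\le\E[J\mid\cG]=\E[I\mid\cG]\le k^{33/16}$. By Lemma \ref{l:31} (2), the centered conditional fourth moment of $J$ is $O(k^6)$. The right-hand side thus tends to zero uniformly on $\Omega_k$. Since $\Psi=1$ on $\{\mathcal W>k^{7/4}\}$, the claim follows.

\noindent{\bf Step III:} Steps I and II also apply to $D^-$. By \eqref{:37},
\[
\E[\mathbf 1_{\Omega_k}F\,(D^++D^-)]=-\E\big[\mathbf 1_{\Omega_k}\big((\partial_a-\partial_{a+1})F+2F(G_a-G_{a+1})\big)\big],
\]
with all functions evaluated at time $t$. By \eqref{:33}--\eqref{:35} and stationarity, the right-hand side converges to $2\E[FD_a]$ uniformly in $t$. We bound the negative parts of $D^\pm$ by \eqref{:39} and obtain \eqref{:38}. Letting $T\to\infty$ gives $\E[FD_a]\ge0$ for all such $F$, and so $D_a\ge0$.
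\end{proof}

\subsection{Identification of the logarithmic derivative}\label{s:33}
For a non-negative, non-increasing vector $\alpha\in\R^n$, we set
\begin{gather*}
P^n(\alpha)=2\gamma\sum_{i<j\le n}\frac{\alpha_i-\alpha_j}{x_{ij}^3},\qquad
\Pi^n(\alpha)=\sum_{i<j\le n}c_{ij}(\alpha_i-\alpha_j)(u_i-u_j),\\
\Gamma^n(\alpha)=\theta^2\sum_{i\le n}\alpha_i\sum_{j\le n<l,\ j\ne i}\frac1{x_{ij}x_{jl}x_{il}} .
\end{gather*}
The first is non-negative, and so is the second by Proposition \ref{l:key}.

\begin{lemma}\label{l:33}
Let $\chi$ be a bounded function of the gaps that is locally Lipschitz in $x_1,\dots,x_n$, with $|\nabla\chi|\le C(1+\sum_{a\le n}y_a^{-1})$ in these variables. Then
\begin{equation}\label{:310}
\E\big[\chi\big(P^n(\alpha)+\Pi^n(\alpha)-\Gamma^n(\alpha)\big)\big]=-\tfrac12\E[\nabla\chi\cdot\cC^n\alpha].
\end{equation}
\end{lemma}
\begin{proof}
Let $f=\alpha\cdot G^n$, so that $\nabla f=-\cC^n\alpha$. Up to a term independent of $j$, we have $o_j=G_j^n+r_j+u_j$, where $r_j=\theta\sum_{l>n}(x_{jl}^{-1}-x_{1l}^{-1})$. Using \eqref{:31} and $r_j-r_i=\theta\sum_{l>n}x_{ij}/(x_{jl}x_{il})$, we find
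\[
\tfrac12\Delta f+o\cdot\nabla f=-P^n(\alpha)+\Gamma^n(\alpha)-\Pi^n(\alpha).
\]
Thus \eqref{:310} is \eqref{:34} for the vector field $\chi\nabla f$.

To justify this use of \eqref{:34}, we may assume $\chi\ge0$. We write
\[
\cC^n\alpha=\sum_{a<n}\Xi_a(e_a-e_{a+1}),\qquad\Xi_a=\sum_{i\le a<j\le n}c_{ij}(\alpha_i-\alpha_j)\ge0 .
\]
Let $F$ be $\chi\Xi_a$ with each $c_{ij}$ replaced by $\theta(x_{ij}+\varepsilon)^{-2}$. Then \eqref{:34} gives
\[
\E[FD_a]=-\E[\tfrac12(\partial_a-\partial_{a+1})F+FH_a].
\]
As $\varepsilon\downarrow0$, the left-hand side converges monotonically. The right-hand side converges by \eqref{:33}, \eqref{:35}, and dominated convergence.
\end{proof}

We write $\Gamma_n=\Gamma^n(e_1)=\theta^2\sum_{2\le j\le n<l}(s_jx_{jl}s_l)^{-1}$. By \eqref{:33} and H\"older's inequality,
\begin{equation}\label{:311}
\E\Gamma_n\le C\sum_{j\le n<l}j^{-2/3}\,\frac{l^{1/3}}{l-j}\,l^{-2/3}\le C .
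\end{equation}
For $K\in\mathbb N$, let $\omega=\omega^K$ be the probability vector proportional to $\min\{1,(3-i/K)_+\}$. Then $|\omega_i-\omega_j|\le CK^{-2}\min\{|i-j|,K\}$. By \eqref{:33},
\begin{equation}\label{:312}
\Big\|\sum_{i<j}c_{ij}(\omega_i-\omega_j)\Big\|_{3/2}\le CK^{-1/3}\log(2K).
\end{equation}

\begin{proposition}\label{l:34}
The sequence $n^{-2/3}s_n$ is tight, and $D_a=0$ a.s.\ for every $a$.
\end{proposition}
\begin{proof}
{\bf Step I:} Taking $\alpha=e_1$ and $\chi=1$ in \eqref{:310} and using \eqref{:311}, we see that
\[
\Pi:=\sum_{j\ge2}c_{1j}(u_1-u_j)
\]
is integrable.

Fix a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $M\ge2$, we take $\alpha=e_1$ and $\chi=1-\psi(s_n/(Mn^{2/3}))$. The right-hand side of \eqref{:310} is then $O(n^{-2/3})$. On the support of $\chi$, we have $1/s_l\le1/(Mn^{2/3})$ for $l>n$. We may thus replace the factor $l^{-2/3}$ in \eqref{:311} by $l^{-1/2}n^{-1/6}M^{-1/4}$. This gives
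\[
\limsup_{n\to\infty}\E[P_1\,;s_n\ge2Mn^{2/3}]\le CM^{-1/4}.
\]
Because $P_1>0$ a.s., tightness follows.

\noindent{\bf Step II:} Let $n>8K$ and $\cY=\sum_{a=K}^{4K}y_a^{-3}$. Note that $\E\cY\le CK^2$. We set
\[
\chi=\chi_1\chi_2,\qquad\chi_1=\psi\Big(\frac{\log(\cY/K^2)}{\log M}\Big),\qquad\chi_2=\psi\Big(\frac{s_{8K}}{MK^{2/3}}\Big).
\]
By Step I, $\lim_{M\to\infty}\limsup_{K\to\infty}\PP(\chi\ne1)=0$. We claim that
\begin{equation}\label{:313}
\chi\,\Pi^n(\omega)\le C_M\sum_{j>4K}c_{1j}(u_1-u_j).
\end{equation}
On the support of $\chi$, we have $\cY\le M^2K^2$ and $s_{8K}\le2MK^{2/3}$. By \eqref{:32}, $x_{K,2K}$ and $x_{3K,4K}$ are at least $K^{2/3}/C_M$ there. Only pairs with $i<3K$ and $j>2K$ contribute to $\Pi^n(\omega)$. We divide them into three classes.

If $j>4K$, then $c_{ij}\le C_Mc_{1j}$. These pairs are bounded by the right-hand side of \eqref{:313}.

If $i<K$ and $j\le4K$, then $c_{ij}\le C_MK^{-4/3}$. These pairs contribute at most $C_MK^{-1/3}(u_1-u_{4K})$.

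If $K\le i<j\le4K$, then $c_{ij}\le\theta(j-i)^{-8/3}\cY^{2/3}$ by \eqref{:32}. These pairs contribute at most
\[
CK^{-2}\sum_{a<4K}D_a\sum_{K\le i\le a<j\le4K}(j-i)^{-5/3}\cY^{2/3}\le C_MK^{-1/3}(u_1-u_{4K}).
\]
Finally, $K^{-1/3}(u_1-u_{4K})\le C_M\sum_{4K<j\le8K}c_{1j}(u_1-u_j)$. This proves \eqref{:313}.

\noindent{\bf Step III:} Let $z=\cC^ne_1$ or $z=\cC^n\omega$. We estimate $\E|\nabla\chi\cdot z|$ uniformly in $n$. The contribution of $\nabla\chi_2$ is $O(K^{-2/3})$ by \eqref{:33} and \eqref{:312}. Because $\sum_{a=K}^{4K}y_a^{-4}\le\cY^{4/3}$,
\[
|\nabla\chi_1\cdot z|\le\frac C{\log M}\,\cY^{1/3}\max_{K\le j\le4K+1}|z_j| .
\]
For $z=\cC^ne_1$, the maximum is $c_{1K}$. For $z=\cC^n\omega$, \eqref{:32} bounds it by
\[
CK^{-2}\Big(\sum_{a\le8K}y_a^{-3}\Big)^{2/3}+CK^{-1}\sum_{l>8K}c_{4K+1,l}.
\]
In both cases, its $L^{3/2}$-norm is $O(K^{-2/3})$. Since $\|\cY^{1/3}\|_3\le CK^{2/3}$, we obtain
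\begin{equation}\label{:314}
\E|\nabla\chi\cdot z|\le C/\log M+CK^{-2/3}.
\end{equation}

\noindent{\bf Step IV:} For $i<3K<j\le n<l$, we have $x_{ij}x_{il}\le s_js_l$. The terms of $\Gamma^n(\omega)$ and $\Gamma_n$ with $j\le3K$ tend to zero in $L^1$ as $n\to\infty$. Hence
\[
\liminf_{n\to\infty}\E[\chi(\Gamma^n(\omega)-\Gamma_n)]\ge0 .
\]
By Lemma \ref{l:32},
\[
\E P^n(\omega)\le\sum_m(\omega_m-\omega_{m+1})\,gm=g .
\]
We now compare \eqref{:310} for $\alpha=e_1$ and for $\alpha=\omega$. Letting $n\to\infty$ and using \eqref{:313} and \eqref{:314}, we find
\[
\E[\chi(P_1+\Pi)]\le g+C_M\E\sum_{j>4K}c_{1j}(u_1-u_j)+\frac C{\log M}+CK^{-2/3}.
\]
Let $K\to\infty$ and then $M\to\infty$. Because $\Pi$ is integrable and $\E P_1=g$, we obtain $\E\Pi\le0$. Hence $u_j=u_1$ for all $j$.
\end{proof}

\subsection{The ISDE for the gaps}\label{s:34}
Let $\cT=\bigcap_k\sigma[L_j\,;j>k]$. For $t\in\R$, we set
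\begin{equation}\label{:315}
W_a(t)=y_a(t)-y_a(0)-\int_0^tH_a(r)\,dr .
\end{equation}

\begin{proposition}\label{l:35}
The process $W=(W_a)_{a\in\mathbb N}$ has the law of $(B_a-B_{a+1})_{a\in\mathbb N}$, where the $B_i$ are independent two-sided Brownian motions. Furthermore, $W$ is independent of $\cT$.
\end{proposition}
\begin{proof}
In the notation of Subsection \ref{s:32}, the increments of
\[
y_a-\int(G_a^k-G_{a+1}^k+D^+)\,dt
\]
on $[0,1]$ are those of $B_a-B_{a+1}$. The increments of $B$ on $[0,1]$ are independent of $\cF_0$, which contains $\cT\vee\sigma[X(r)\,;r\le0]$. By \eqref{:38} and $D_a=0$, we have $\int_0^1|D^+|dt\to0$ in probability as $k\to\infty$ and then $T\to\infty$. Hence $W$ has the stated law on $[0,1]$, and there it is independent of $\cT\vee\sigma[X(r)\,;r\le0]$. By stationarity, the same holds on every unit interval, which proves the claim.
\end{proof}

\begin{lemma}\label{l:36}
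We have $\Gamma_n\to g$ in $L^1$.
\end{lemma}
\begin{proof}
Let $\chi_n=\tanh(\Gamma_n-g)$. It suffices to show that $\E[\chi_n(\Gamma_n-g)]\to0$. We apply \eqref{:310} with $\alpha=e_1$ and $\chi=\chi_n$.

Let $\kappa=\sum_{j\ge2}c_{1j}$. The logarithmic derivative of $(s_jx_{jl}s_l)^{-1}$ along $\cC^ne_1$ is at most $3\kappa/s_j+c_{1j}/x_{j,n+1}$ in absolute value. Let $\Gamma_n^{<J}$ be the sum of the terms of $\Gamma_n$ with $j<J$. Since $\Gamma_n/\cosh^2(\Gamma_n-g)$ is bounded,
\[
|\nabla\chi_n\cdot\cC^ne_1|\le C\Big(\frac\kappa{s_J}+\frac\kappa{s_2}\min\{1,\Gamma_n^{<J}\}+\sum_{j=2}^n\frac{c_{1j}}{x_{j,n+1}}\Big).
\]
By \eqref{:33}, this tends to zero in $L^1$ as $n\to\infty$ and then $J\to\infty$. Thus
\begin{equation}\label{:316}
\E[\chi_n(\Gamma_n-g)]=\E[\chi_n(P_1-g)]+o(1).
\end{equation}

We next show that $\Gamma_n(t)-\Gamma_n(0)\to0$ in probability for each fixed $t>0$. By \eqref{:33},
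\[
\Big|\sum_{a<j}H_a\Big|\le\theta\sum_{2\le l\le2j}\frac1{s_l}+\theta\sum_{l\le2j,\,l\ne j}\frac1{|x_{jl}|}+\theta s_j\sum_{l>2j}x_{jl}^{-2}=:\ell_j+s_j\ell_j',
\]
where $\E\ell_j\le Cj^{1/3}\log j$ and $\E\ell_j'\le Cj^{-1/3}$. Proposition \ref{l:35}, Gronwall's lemma, and the tightness of $j^{-2/3}s_j$ show that $j^{-2/3}(s_j(t)-s_j(0))\to0$ in probability.

By \eqref{:311}, the terms of $\Gamma_n$ outside the range $j\ge\varepsilon n$, $l\le n/\varepsilon$, $l-j\ge\varepsilon n$ have total $L^1$-norm $O(\varepsilon^{1/3})$. Within this range, \eqref{:32} shows that $1/s_j$, $1/x_{jl}$, and $1/s_l$ are at most $\Lambda_nn^{-2/3}$ at both times, where $\Lambda_n$ is tight. The sum of these terms therefore changes by at most
\[
C_\varepsilon\Lambda_n^4\,\frac1n\sum_{\varepsilon n\le j\le n/\varepsilon}n^{-2/3}|s_j(t)-s_j(0)| .
\]
The summands tend to zero in probability and are bounded by a common tight sequence. This proves the assertion.

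By stationarity, it follows that
\[
\E[\chi_n(P_1-g)]=\E\Big[\chi_n(0)\,\frac1T\int_0^T(P_1(t)-g)\,dt\Big]+o(1)
\]
for each $T$. By Lemma \ref{l:32}, the time average tends to zero in $L^1$ as $T\to\infty$. Together with \eqref{:316}, this completes the proof.
\end{proof}

\subsection{Loop equation and rigidity}\label{s:35}
For $z\in\mathbb C\setminus(-\infty,0]$, let $d=\mathrm{dist}(z,(-\infty,0])$ and $f_j=f_j(z)=1/(z+s_j)$. Given a real random variable $c$, we set
\begin{gather*}
Y(z)=c+\sum_{j\ge1}\big(f_j(z)-f_j(1)\big),\qquad A=\sum_{j\ge1}|f_j|^2,\qquad Q=YY'+\frac{\theta-1}{2\theta}Y''-\frac12,\\
\varrho=(1+d^2|Y|^2)^{1/2},\qquad\tau=(1+d^4A^2+d^2A\varrho)^{1/2},\qquad\Upsilon=d^3Q/\tau .
\end{gather*}
Here primes denote derivatives in $z$. Note that $|Y'|\le A$ and $|Y''|\le2A/d$.

\begin{lemma}\label{l:37}
On an extension of the probability space, $c$ can be chosen so that $\sup_z\|\Upsilon(z)\|_p<\infty$ for every $p<\infty$.
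\end{lemma}
\begin{proof}
We first take $c=c_K$ such that
\[
\theta Y=\lim_{n\to\infty}\Big(\theta\sum_{j\le n}f_j-\omega^K\cdot G^n\Big).
\]
By Proposition \ref{l:34}, $\theta c_K$ is the sum of $o_1-\omega^K\cdot o$ and a variable that does not depend on $K$. Hence $c_K$ is tight.

Let $n>3K$ and $\Phi_n=\sum_{j\le n}f_j^2$. We consider the vector field $\xi_i=f_i^2-\Phi_n\omega_i$, $i\le n$, whose components sum to zero. We have $x_{ij}^{-1}-f_j=f_j/(f_ix_{ij})$. Using Proposition \ref{l:34} and antisymmetry, we obtain
\[
\xi\cdot o=\theta\Big(\Phi_nY-\sum_{i\le n}f_i^3+\sum_{i\le n<l}\frac{f_if_l}{x_{il}}\Big).
\]
The products $s_if_i$ are bounded and tend to $1$. By Lemma \ref{l:36}, the last sum thus converges in $L^1$ to $g/\theta^2=1/2$. Furthermore,
\[
\operatorname{div}\xi=2\sum_{2\le i\le n}f_i^3+O\big(A/(Kd)\big).
\]

Let $F$ be a smooth function of $(Y,Y',Y'',A)(z)$ that vanishes when $A+|Y|$ is large. We apply \eqref{:34} to $F\xi$. On the support of $F$, the derivative of $\omega\cdot G$ along $\xi$ tends to zero in $L^1$ as $K\to\infty$, by \eqref{:312}. The terms containing $\Phi_n\omega_i$ in the derivatives of the $f_j$ also vanish in this limit.

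We let $n\to\infty$, and then $K\to\infty$ along a subsequence for which $c_K$ converges in law jointly with the gaps. The law of the gaps is fixed, so expectations of bounded functions that are measurable in the gaps and continuous in $c$ converge. We obtain
\begin{equation}\label{:317}
\E\big[F\,(\theta d^3Q+d^3z^{-3})\big]=\tfrac12\E[\fD F].
\end{equation}
Here $\fD=d^3\sum_j(f_1^2-f_j^2)\,\partial/\partial s_j$, and it acts on $Y$ by termwise differentiation of $\sum_jf_j$.

Applying $\fD$ to any of $dY$, $d^2Y'$, $d^3Y''$, $d^2A$, or their conjugates gives a quantity bounded by $Cd^2A$. Hence
\[
|\fD(d^3Q)|+|\fD(d^3\bar Q)|\le C\tau^2,\qquad|\fD\tau|\le C\tau,\qquad|\fD\Upsilon|+|\fD\bar\Upsilon|\le C(\tau+|\Upsilon|).
\]
For $R\ge1$, let $\chi=\psi(d^2A/R)\psi(\varrho/R)$, where $\psi$ is the cutoff function used in Proposition \ref{l:34}. Then $|\fD\chi|\le C$. For $p\in\mathbb N$, we take $F=\tau^{-1}\bar\Upsilon|\Upsilon|^{2p}\chi^{2p+2}$ in \eqref{:317} and find
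\[
\E(\chi|\Upsilon|)^{2p+2}\le C_p\,\E(1+\chi|\Upsilon|)^{2p+1}.
\]
Both sides are finite, and $C_p$ does not depend on $z$ or $R$. Letting $R\to\infty$ proves the lemma.
\end{proof}

\begin{proposition}\label{l:38}
The limit $\zeta=-\lim_j(s_j+\fa_j)$ exists a.s. The variables $\hat X_j=-s_j-\zeta$ satisfy
\begin{equation}\label{:318}
\|\hat X_j-\fa_j\|_p\le C_p\,j^{-1/15}\qquad(j\in\mathbb N,\ p<\infty).
\end{equation}
\end{proposition}

We deduce Proposition \ref{l:38} from Lemma \ref{l:37} in Section \ref{s:6}.

\section{Proof of the main theorems}\label{s:4}
\subsection{Proof of Theorem \ref{l:21}: The Gibbs property}\label{s:41}
Let $X^N$ be the stationary solution of \eqref{:11}. Its particles do not collide. By the Girsanov and It\^o formulas, its bridges are Brownian bridges restricted to ordered paths and weighted by $\exp(-\int\Delta\psi/(2\psi)\,dt)$, with $\psi$ as in \eqref{:13}. Subtracting $gt^2/2$ removes the linear term of \eqref{:13}, by the Cameron--Martin formula. Hence $X^N-gt^2/2$ satisfies \As{GP} for $k<N$, with the sums stopped at $N$ and with the extra factor
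\begin{equation}\label{:41}
\exp\Big(-\frac g{4N^{2/3}}\int_{t_1}^{t_2}\sum_{i\le k}(x_i+gt^2/2)^2dt\Big).
\end{equation}
The proof of Lemma \ref{l:31} (1) applies to this system. Taking $F=1$ and using stationarity, we obtain
\[
\E P_m=gm+\frac g{2N^{2/3}}\sum_{i\le m}\E X_i^N(0)\le Cm .
\]
Here we used $\E X_1^N(0)\le CN^{2/3}$, which says that the largest eigenvalue of the Gaussian $\beta$-ensemble has mean $O(\sqrt N)$ \cite{LR}.

Thus \eqref{:33} holds uniformly in $N$. By Fatou's lemma, it also holds for $\cA$. In particular, the curves of $\cA$ are a.s.\ distinct at each fixed time, and for $K>2k+2$,
\begin{equation}\label{:42}
\E\int_{t_1}^{t_2}\sum_{j>K}(X^N_{k+1}-X^N_j)^{-2}dt\le C(t_2-t_1)K^{-1/3},
\end{equation}
with the same bound for $\cA$.

We realize $X^N$ and $\cA$ on one probability space so that each curve converges locally uniformly. A resampled curve lies above the $(k+1)$st curve, so \eqref{:42} controls the tails of the sums in \eqref{:21}. The factor \eqref{:41} tends to $1$. Brownian bridges a.s.\ do not touch one another, or a given continuous curve, without crossing. Hence the weights converge in probability, and they are bounded by $1$. The limiting normalizing constant is positive because the endpoints are distinct.

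The conditional laws therefore converge, and \As{GP} passes to the limit. It implies strict ordering at all times, and \eqref{:33} then gives the integrability required of a line ensemble. Condition \As{ST} is inherited from $X^N$. \qed

\subsection{Proof of Theorem \ref{l:22}: Uniqueness}\label{s:42}
Let $L$ and $L'$ be line ensembles satisfying \As{GP} and \As{ST}. By Proposition \ref{l:35}, their noises \eqref{:315} have the same law. We couple $X$ and $X'$ so that they share the noise $W$ and are conditionally independent given $W$. This coupling is stationary.

Let $h_i(t)=\hat X_i(t)-\hat X_i'(t)$, with $\hat X$ as in Proposition \ref{l:38}. We set
\[
\tilde c_{ij}=\frac\theta{x_{ij}x'_{ij}}>0,\qquad(\tilde\cC h)_i=\sum_{j\ne i}\tilde c_{ij}(h_i-h_j).
\]
By \eqref{:33} and \eqref{:318},
\begin{equation}\label{:43}
\sum_{j\ne i}\|\tilde c_{ij}\|_{3/2}\le Ci^{2/3},\qquad\|h_i\|_p\le C_p\,i^{-1/15}.
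\end{equation}
Subtracting the two copies of \eqref{:315} gives
\[
(h_i-h_j)(t)-(h_i-h_j)(0)=-\int_0^t\big((\tilde\cC h)_i-(\tilde\cC h)_j\big)dr .
\]
We average over $j$ with the weights $\omega^K$ and let $K\to\infty$. By \eqref{:43}, $\omega^K\cdot h\to0$ in $L^1$. The bound \eqref{:312} also holds for $\tilde c_{ij}$, so $\omega^K\cdot\tilde\cC h\to0$ in $L^1$. Hence $h_i$ has an absolutely continuous version with $\dot h_i=-(\tilde\cC h)_i$.

Stationarity of $h_i^{30}$ now gives $\E[h_i^{29}(\tilde\cC h)_i]=0$. We sum over $i$. The double sum converges absolutely by \eqref{:43}, because $\sum_ii^{2/3-29/15}<\infty$. Thus
\[
\E\sum_{i<j}\tilde c_{ij}(h_i-h_j)(h_i^{29}-h_j^{29})=0 .
\]
All terms are non-negative, so $h_i$ does not depend on $i$. By \eqref{:43}, $h=0$.

We have shown that the law of $\hat X$ is the same for all ensembles satisfying \As{GP} and \As{ST}. By Theorem \ref{l:21}, we may take $X'=\cA$. Because $\cA_j-\fa_j\to0$, we have $\hat\cA=\cA$, and so $\hat X$ has the law of $\cA$. Taking instead for $X'$ a copy of $X$, we see from conditional independence that $\hat X$ is a measurable function of $W$. By Proposition \ref{l:35}, $\hat X$ is independent of $\cT$.

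It remains to study
\[
Z(t)=X_1(t)-\hat X_1(t)=\lim_{j\to\infty}(X_j(t)-\fa_j),
\]
which is $\cT$-measurable. For a tent function $\varphi$,
\[
\cN_1(\varphi)=\int\dot\varphi\,dZ+\Big(\int\dot\varphi\,d\hat X_1-\int\varphi\,(P_1-g)\,dt\Big).
\]
By Lemma \ref{l:31}, $\E[\cN_1(\varphi)\mid\cT]=0$. The term in parentheses is a function of $\hat X$, so it is independent of $\cT$. It has mean zero by stationarity, \eqref{:318}, and Lemma \ref{l:32}.

Hence $Z(t+r)-2Z(t)+Z(t-r)=0$ a.s.\ for all $t$ and $r$. The stationary sequence $(Z(nr))_{n\in\mathbb Z}$ is then an arithmetic progression, and so it is constant. Therefore $X=\hat X+Z(0)$, where $Z(0)$ is independent of $\hat X$. \qed

\subsection{Proof of Theorem \ref{l:23}: Extremality and mixing}\label{s:43}
Conditions \As{GP} and \As{ST} are preserved under vertical shifts and mixtures. By Theorems \ref{l:21} and \ref{l:22}, taking the law of $Z$ is an affine bijection from the laws satisfying them onto the probability measures on $\R$. This gives (1).

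We saw in Subsection \ref{s:42} that $\cA$ is a measurable function of $W$, and that $\cA$ and the increments of $W$ are jointly stationary. The increments of $W$ are mixing under time shifts. This gives (2). \qed

\section{Appendix 1: Estimates of the linearized Dyson flow}\label{s:5}
Let $x$ be a continuous path in $\{x_1>\dots>x_k\}$ defined on $[t,T]$, and let $\cC=\cC^k$ be evaluated along it. Let $\xi$ solve $\dot\xi=-\cC\xi$ with $\xi(t)=e_a-e_{a+1}$, where $k>4a$.

\begin{lemma}\label{l:51}
\textup{(1)} We have $|\xi_j|\le1$, $\sum_j|\xi_j|\le2$, and $\xi(T)\cdot x(T)\ge0$.\\
\textup{(2)} If $\int_t^T\sum_{m<k}y_m^{-2}dr\le k^{7/4}$, then $|\xi_j(r)|\le Ck^{-5/4}$ for $j\ge k/2$ and $r\in[t,T]$. The constant depends only on $a$ and $\beta$.
\end{lemma}
\begin{proof}
The flow is that of the Markov chain with symmetric jump rates $c_{ij}$. This gives the first two bounds in (1).

Let $h$ solve $\dot h=\cC h$ with $h(T)=x(T)$. Then $\xi\cdot h$ is constant. In reversed time, the derivative of $h_m-h_{m+1}$ is a multiple of $h_m-h_{m+1}$ plus
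\[
\sum_{j>m+1}(c_{m+1,j}-c_{mj})(h_{m+1}-h_j)+\sum_{j<m}(c_{mj}-c_{m+1,j})(h_j-h_m).
\]
This is a combination of the other differences $h_l-h_{l+1}$ with non-negative coefficients. Hence $h$ remains non-increasing in its index, and $\xi(T)\cdot x(T)=h_a(t)-h_{a+1}(t)\ge0$.

For (2), we separate the long jumps as in \cite{BGK} and use the method of Davies \cite{Da} for the short ones. It suffices to bound the solution $\eta$ started from $e_a$ or $e_{a+1}$. Let $\mathcal V=\sum_{m<k}y_m^{-2}$, so that $c_{ij}\le\theta\mathcal V|i-j|^{-3}$ by \eqref{:32}. Let $\eta^\circ$ be the solution obtained by keeping only the rates with $|i-j|\le k/100$. Since $\sum_i\eta_i=1$, Duhamel's formula gives
\[
0\le\eta_j\le\eta_j^\circ+\int_t^T\max_{|i-l|>k/100}c_{il}\,dr\le\eta_j^\circ+Ck^{-5/4}.
\]
Let $\lambda=10k^{-1}\log k$ and $E=\sum_ie^{2\lambda i}(\eta_i^\circ)^2$. Then
\[
\dot E\le2E\max_i\sum_{0<|i-j|\le k/100}c_{ij}\big(\cosh(\lambda(i-j))-1\big)\le Ck^{-19/10}(\log k)^3\,\mathcal VE .
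\]
By the assumption, $E$ stays bounded uniformly in $k$. Hence $\eta_j^\circ\le Ce^{-\lambda j}\le Ck^{-5}$ for $j\ge k/2$.
\end{proof}

\section{Appendix 2: Proof of Proposition \ref{l:38}}\label{s:6}
Let $Y$ be as in Lemma \ref{l:37}. At $z=1,2$, we have $A=-Y'\ge1/4$. The definition of $\Upsilon$ gives
\[
A|Y|\le C(1+|\Upsilon|)\big(A+(A|Y|)^{1/2}\big),
\]
and so $|Y|\le C(1+|\Upsilon|)^2$ at these points. Moreover, $A(2)\le Y(1)-Y(2)$. Hence
\[
\cK=1+|Y(1)|+A(2)+\Big(\int_{\operatorname{Im}z>0}\frac{|\Upsilon(z)|^{500}}{(1+|z|)^3}\,d^2z\Big)^{1/500}
\]
has finite moments of all orders. The rest of the proof is deterministic.

Let $\eta=\operatorname{Im}z>0$ and $\delta=1/100$. We have $\operatorname{Im}Y=-\eta A<0$ and $d\ge\eta$. Therefore
\[
|Y'|\le|Y|/\eta,\qquad|Y''|\le2|Y|/\eta^2,\qquad|Q|\le C|\Upsilon|(|Y|\eta^{-2}+\eta^{-3}).
\]
By the first bound, $|Y|$ varies by a bounded factor on the disc of radius $\min\{\eta,1\}/2$ around $z$. We apply the sub-mean value property of $|Q|^{500}$ on this disc and obtain
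\begin{equation}\label{:61}
|(Y^2)'-1|\le C\cK(1+|z|)^\delta(|Y|\eta^{-2}+\eta^{-3})\quad\text{for }\eta\ge(1+|z|)^{-1}.
\end{equation}

We first integrate \eqref{:61} along the imaginary axis. Since $|Y(\ii)|\le C\cK$, we find $|Y(\ii\eta)|\le C(\cK+\sqrt\eta)$ for $\eta\ge1$. Consequently, the limit $\zeta_*=\lim_{\eta\to\infty}(\ii\eta-Y(\ii\eta)^2)$ exists, $|\zeta_*|\le C\cK^2$, and
\begin{equation}\label{:62}
|Y^2-(z-\zeta_*)|\le C\cK^2|z|^{\delta+1/2}/\eta
\end{equation}
for $z=\ii\eta$, $\eta\ge1$.

Let $C_0$ be a large constant, $R\ge(C_0\cK)^{100}$, and $\eta_0=R^{-1/10}$. We follow the polygonal path through the points
\[
\ii(C_0\cK)^3,\qquad\ii R,\qquad-R+\ii R,\qquad-R+\ii\eta_0 .
\]
On the last two segments, \eqref{:61} propagates \eqref{:62} as long as $|Y|^2\le4|z|$. The right-hand side of \eqref{:62} and $|\zeta_*|$ are at most $|z|/10$ on the path, so this condition never fails. Since $\operatorname{Im}Y<0$ on the imaginary axis, we conclude that
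\begin{equation}\label{:63}
Y(z)=-(z-\zeta_*)^{1/2}+O(\cK^2|z|^\delta/\eta)
\end{equation}
on the path. Here the principal square root is continued along the path.

We set
\[
\Theta(z)=\frac1\pi\Big(c\eta+\sum_j\big(\arg(z+s_j)-\eta f_j(1)\big)\Big).
\]
Then $d\Theta=\pi^{-1}\operatorname{Im}(Y\,dz)$ and $|\Theta(\ii)|\le C\cK$. The segment from $\ii$ to $\ii(C_0\cK)^3$ contributes $O(\cK^{9/2})$ to $\Theta$. Let $\zeta=\operatorname{Re}\zeta_*$. Integrating \eqref{:63}, we obtain, for $\eta=\eta_0$ and $\eta=2\eta_0$,
\[
\Theta(-R+\ii\eta)=\frac2{3\pi}\operatorname{Re}(R+\zeta_*-\ii\eta)^{3/2}+O(R^{2/5})=\frac2{3\pi}(R+\zeta)^{3/2}+O(R^{2/5}).
\]
For real $t$, we have
\[
\big|2\arg(t+\ii)-\arg(t+2\ii)-\pi\mathbf 1(t\le0)\big|\le C/(1+t^2).
\]
We sum this over $t=(s_j-R)/\eta_0$. The terms of $\Theta$ linear in $\eta$ cancel, and we find
\[
\big|2\Theta(-R+\ii\eta_0)-\Theta(-R+2\ii\eta_0)-\#\{j\,;s_j\le R\}\big|\le C\eta_0|Y(-R+\ii\eta_0)|\le CR^{2/5}.
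\]
Thus
\[
\#\{j\,;s_j\le R\}=\frac2{3\pi}(R+\zeta)^{3/2}+O(R^{2/5})\qquad\text{for all }R\ge(C_0\cK)^{100}.
\]
Inverting this relation gives $|s_j+\zeta+\fa_j|\le Cj^{-1/15}$ for $j\ge(C_0\cK)^{200}$. In particular, $\zeta=-\lim_j(s_j+\fa_j)$ is a function of the gaps. For smaller $j$, monotonicity of $s_j$ gives $|s_j+\zeta+\fa_j|\le C\cK^{200}$. Because $\cK$ has moments of all orders, \eqref{:318} follows. \qed

\end{document}
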